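# The linear arithmetic fundamental lemma and the Guo–Jacquet fundamental lemma in all ranks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Mihatsch reduced the linear arithmetic fundamental lemma (AFL) for $GL_{2n}$ to the basic isogeny class, assuming the Guo–Jacquet fundamental lemma (FL) for the spherical Hecke algebra. We prove both the FL and the AFL for every $n$, every spherical Hecke function and every isogeny class. This includes the biquadratic case, and the base field is any non-archimedean local field. When the two quadratic fields coincide, the AFL needs a parity condition, which excludes only intersections that are trivially empty. The proof is local.

## 1. Introduction

### 1.1. Setting

We use the definitions of [LM]. Let $F$ be a non-archimedean local field with integers $O$, uniformizer $\pi$, valuation $v$ and residue cardinality $q$. Put $V=F^{2n}$, $\Lambda_\circ=O^{2n}$, $G=GL(V)$ and $K=GL(\Lambda_\circ)$, with $\operatorname{vol}K=1$. For $f$ in the spherical Hecke algebra $\mathcal H$, put $f(g\Lambda_\circ,g'\Lambda_\circ)=f(g^{-1}g')$. Indices $[\Lambda:\Lambda']\in\mathbb Z$ of lattices are relative lengths.

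Let $E_1,E_2$ be separable quadratic field extensions of $F$, at least one of them unramified. Put $E_0=F\times F$, and let $E_3\subset E_1\otimes E_2$ be the fixed algebra of the product of the two conjugations. A regular semisimple pair of embeddings $\beta:(E_1,E_2)\to \operatorname{End}V$ or $\alpha:(E_0,E_3)\to\operatorname{End}V$ has an étale centralizer $L$ of degree $n$. The orbital integrals are
$$O(\beta,f)={\sum}' f(\Lambda_1,\Lambda_2),\qquad O(\alpha,f,s)={\sum}' f(\Lambda_0,\Lambda_3)(-1)^{i_+}q^{(i_--i_+)s/2}.$$
Here $\Lambda_j$ is an $O_{E_j}$-lattice, $\Lambda_0=\Lambda_0^+\oplus\Lambda_0^-$, and $i_\pm=[\Lambda_3:O_{E_3}\Lambda_0^\pm]$. The sums run over $L^\times$-orbits, weighted by the inverse volume of the stabilizer, with $\operatorname{vol}O_L^\times=1$. Put $\partial O(\alpha,f)=(\log q)^{-1}\frac{d}{ds}O(\alpha,f,s)|_{s=0}$.

Let $\mathbb X$ be a strict $\pi$-divisible $O$-module over $\overline{\mathbb F}_q$ of dimension $1$ and height $2n$. A pair $\beta:(E_1,E_2)\to\operatorname{End}^0\mathbb X$ defines cycles $Z(\beta_1),Z(\beta_2)$ on the Rapoport–Zink space of $\mathbb X$. Their intersection number with the Hecke correspondence of $f$, counted modulo $L^\times$ with the same weights, is $\operatorname{Int}(\beta,f)$ [LM, Def. 3.9].

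### 1.2. Previous results

The FL [LM, Conj. 2.10] was known in the following cases:

- $E_1=E_2$ and $f=1_K$ (Guo [Gu]);
- $n=1$ (Howard–Li [HL]);
- $n=2$ and $f=1_K$, and for $f=1_K$ on certain special orbits in higher rank (Li [Li3]).

The linear AFL goes back to W. Zhang and Li [Li1] and was extended in [HL, LM]. For connected $\mathbb X$ it was known for $n=1$ [Li1, HL], and for $n=2$ with $f=1_K$ [Li2, Li3]. The papers [Li1, HL] also express the intersection number in every rank as an integral of a resultant. Li and Mihatsch [LM] reduced the AFL for $\mathbb X$ to the AFL for its identity component, assuming the FL for the étale part. This yields cases in which the identity component has height at most $4$.

### 1.3. New results

**Theorem A.** For all $n$, all $f\in\mathcal H$ and all matching regular semisimple pairs $\alpha,\beta$ in $\operatorname{End}V$,
$$O(\alpha,f,0)=O(\beta,f).$$

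**Theorem B.** Let $n$, $\mathbb X$ and $f\in\mathcal H$ be arbitrary. Let $\alpha$ match a regular semisimple pair $\beta$ in $\operatorname{End}^0\mathbb X$.

1. If $E_1\not\cong E_2$, then $\partial O(\alpha,f)=\operatorname{Int}(\beta,f)$.
2. If $E_1=E_2$, put $\beta^c=(\beta_1,\bar\beta_2)$, where $\bar\beta_2$ is the conjugate embedding. Then
$$\partial O(\alpha,f)=\operatorname{Int}(\beta,f)+\operatorname{Int}(\beta^c,f).$$
In particular, write $\beta_2=\gamma\beta_1\gamma^{-1}$. If $v(\det g)\equiv\operatorname{ht}\gamma \pmod 2$ on the support of $f$, then $\partial O(\alpha,f)=\operatorname{Int}(\beta,f)$.

In the opposite parity the intersection for $\beta$ is empty. The parity condition is missing from [LM, Conj. 1.1 and 3.10] and, contrary to the unproved assertion in [LM, Rmk. 3.11(3)], it is necessary. Indeed, $\beta^c$ matches $(\alpha_0,\bar\alpha_3)$, which by definition has the same orbital integrals as $\alpha$. But for connected $\mathbb X$, exactly one of $\operatorname{Int}(\beta,1_K)$ and $\operatorname{Int}(\beta^c,1_K)$ is nonzero.

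### 1.4. Method

Orbital integrals are functions of a monic polynomial $P$. We study a regularization $\mathcal R$ of the integral operator with kernel $|\operatorname{Res}(P,P_1)|^{-1}$. We show that $\mathcal R$ is the radial part of the derivative of an intertwining operator, and so compute its action on both kinds of orbital integrals (Corollary 6.2). On half of the irreducible polynomials both kinds satisfy the same equation, and a uniqueness argument gives Theorem A. On the other half $\mathcal R$ produces $\partial O$, which gives Theorem B.

Deducing a fundamental lemma from compatibility with a transform is an idea of Jacquet [Ja]. It is used for other comparisons by Beuzart-Plessis [BP] and Mao–Wan [MW]. Our operator is a relative of Burnol's conductor operator [Bu], and the test functions in §7 are ultrametric wavelets as in [Ko]. We do not use any previously known case of the FL or the AFL.

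## 2. Pairs and lattices

### 2.1. The invariant polynomial

We take $E_1$ unramified; Lemma 2.1 will deal with the other labelling. Write $O_{E_1}=O[\tau]$ with $\tau+\bar\tau=1$, and $O_{E_2}=O[\zeta]$. Then $\zeta_3=\tau\otimes\zeta+\bar\tau\otimes\bar\zeta$ generates $O_{E_3}$. Let $\chi$ be its characteristic polynomial. After an affine change of $\zeta$, either $\chi=T(T-1)$ or $\chi$ is Eisenstein. For $(E_0,E_3)$ we use the generators $\tau=(1,0)$ and $\zeta=\zeta_3$.

Let $(E,E')$ denote either $(E_1,E_2)$ or $(E_0,E_3)$. We identify a pair of embeddings with the images $(\tau,\zeta)$ of the generators, and put
$$x=\tau\zeta+\bar\zeta\bar\tau,\qquad z=\tau\zeta-\zeta\tau .$$
We recall the following from [HL, §2]; see also [LM, §§2.1–2.2].

The element $x$ is linear and $z$ is antilinear for both algebras, and $z^2=\chi(x)$. The reduced characteristic polynomial $P$ of $x$ over $E$, or equivalently over $E'$, lies in the space $\mathcal A$ of monic polynomials of degree $n$ over $F$. The invariant in [LM] is the polynomial of $(x-\bar\zeta_3)/(\zeta_3-\bar\zeta_3)$, so matching means equality of $P$.

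Put
$$\Delta(P)=\operatorname{disc}(P)\operatorname{Res}(P,\chi),\qquad \omega(P)=v(\operatorname{Res}(P,\chi)).$$
A pair is regular semisimple, or *regular* for short, if and only if $\Delta(P)\ne0$. Its centralizer is then $L=F[x]=F[T]/P$. A regular pair in $\operatorname{End}V$ is determined by $P$ up to conjugacy, and every regular $P$ comes from some $\alpha$.

For irreducible regular $P$, the quaternion algebra $(E_1\otimes L,\chi(x))$ splits exactly when $\omega(P)$ is even. So $P$ comes from some $\beta$ in $\operatorname{End}V$ exactly when $\omega(P)$ is even. A regular pair in a division algebra has irreducible $P$ and odd $\omega(P)$.

We write $O_\alpha(P,f,s)$, $O_\alpha(P,f)=O_\alpha(P,f,0)$, $\partial O(P,f)$ and $O_\beta(P,f)$. The last is zero by definition if no $\beta$ in $\operatorname{End}V$ has polynomial $P$.

We use the reduction formulas [LM, Thms. 2.12 and 3.12]. Suppose a regular pair is the direct sum of two pairs with polynomials $P^0,P^1$. Let $\sum_j f_j^0\otimes f_j^1$ be the partial Satake transform of $f$, and put $r=|\operatorname{Res}(P^0,P^1)|^{-1}$. Then
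$$\begin{aligned}O(\alpha,f,s)&=r\sum\nolimits_j O(\alpha^0,f_j^0,s)\,O(\alpha^1,f_j^1,s),\\ O(\beta,f)&=r\sum\nolimits_j O(\beta^0,f_j^0)\,O(\beta^1,f_j^1),\\ \operatorname{Int}(\beta,f)&=r\sum\nolimits_j \operatorname{Int}(\beta^0,f_j^0)\,O(\beta^1,f_j^1).\end{aligned}\tag{2.1}$$
The last line refers to the connected–étale decomposition of $\mathbb X$. The discriminant factors of [LM] are absorbed by our change of variable.

**Lemma 2.1.** Put $f^\vee(g)=f(g^{-1})$. Then $O_\beta(P,f)=O_\beta(P,f^\vee)$.

*Proof.* Any lattice $\Lambda$ contains an $O_{E_1}$-basis of $O_{E_1}\Lambda$. By elementary divisors, $\Lambda=\bigoplus_i(O+\pi^{m_i}\tau O)e_i$ for a suitable such basis. Hence there is an alternating form for which $\Lambda$ is self-dual and $\tau$ has adjoint $\bar\tau$. Duality permutes the $O_{E_1}$-lattices $\Lambda_1$ and inverts their position relative to $\Lambda$. Thus $\sum_{\Lambda_1}f(\Lambda_1,\Lambda)=\sum_{\Lambda_1}f^\vee(\Lambda_1,\Lambda)$. ∎

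Exchanging $\beta_1$ and $\beta_2$ preserves $x$ and replaces $f$ by $f^\vee$. So the labelling does not matter in Theorem A.

### 2.2. Hecke operators

The algebra $\mathcal H$ acts on families $(\phi_\Lambda)$ indexed by lattices, by $(f\phi)_{\Lambda'}=\sum_\Lambda f(\Lambda,\Lambda')\phi_\Lambda$. Let $\mathsf T_m$ be summation over sublattices of index $m$, and put $a=q^{-1/2}$. The Satake isomorphism identifies $\mathcal H$ with the symmetric Laurent polynomials in $\lambda_1,\dots,\lambda_{2n}$, in such a way that
$$\mathsf L_s:=\sum_{m\ge0}q^{-m(n+s)}\mathsf T_m=\mathsf P_s^{-1},\qquad \mathsf P_s=\prod_i(1-aq^{-s}\lambda_i)\in\mathcal H .$$
Put
$$w=n+\frac{\mathsf P'_0\,\mathsf L_0}{\log q}=\frac12\sum_{i=1}^{2n}\frac{1+a\lambda_i}{1-a\lambda_i}.$$
On the torus $|\lambda_i|=1$ we have
$$\operatorname{Re}w\ge n\frac{1-a}{1+a}>0.\tag{2.2}$$

### 2.3. The split side

For regular $\alpha$, let $V_+=F^n$ and $V_-$ be the image and kernel of $\tau$. Since $z$ is invertible, $V=V_+\oplus\zeta V_+$. Also $V_-=(\zeta-y)V_+$, where $y=x|_{V_+}\in M_n(F)$. We fix $\zeta$ and $V_+$ and let $y$ vary.

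For a lattice $\Lambda$ put
$$\Lambda^+=\Lambda\cap V_+,\qquad\Lambda^\flat=\{u\in V_+:\zeta u\in\Lambda+V_+\},\qquad k(\Lambda)=[\Lambda^\flat:\Lambda^+].$$
The set of $y$ for which $\Lambda$ is $\tau$-stable is a coset of $\operatorname{Hom}(\Lambda^\flat,\Lambda^+)$. Let $\phi_\Lambda$ be its indicator function. We have $\Lambda_0^-=(\zeta-y)\Lambda_0^\flat$, and the $E_3$-linear map $\zeta-y$ has $F$-determinant $\det\chi(y)$. Therefore
$$i_+=[\Lambda_3:\Lambda_0]+k(\Lambda_0)=k(\Lambda_3)+2[\Lambda_3^+:\Lambda_0^+],\qquad i_--i_+=\omega-2k(\Lambda_0).$$
Using the action of $GL(V_+)$ on lattices, we get
$$O_\alpha(P,f,s)=\sum_{\Lambda'}\sum_\Lambda f(\Lambda,\Lambda')(-1)^{k(\Lambda')}q^{(\omega/2-k(\Lambda))s}\operatorname{Orb}(P,\phi_\Lambda).\tag{2.3}$$
Here $\Lambda'$ runs over the $O_{E_3}$-lattices with $\Lambda'^+=O^n$, and $\operatorname{Orb}$ is the usual orbital integral on $M_n(F)$, normalized as in §3.

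In a nonzero term, $i_\pm$ are bounded below in terms of $f$, and $i_++i_-=\omega+2[\Lambda':\Lambda]$. So $k(\Lambda')\le\omega+O_f(1)$. Hence only finitely many terms of (2.3) are nonzero near a given regular $P$.

Applying $z$ to both lattices exchanges $i_+$ and $i_-$. This gives the functional equation $O_\alpha(P,f,s)=(-1)^\omega O_\alpha(P,f,-s)$ of [HL]. Thus
$$O_\alpha(P,f)=0\ \text{ if $\omega$ is odd},\qquad \partial O(P,f)=0\ \text{ if $\omega$ is even}.\tag{2.4}$$

## 3. Three models and an integration formula

Each model consists of a central simple algebra $\mathfrak g$, a subalgebra $\mathfrak h$, and a manifold $X\subset\mathfrak g$ on which $H=\mathfrak h^\times$ acts by conjugation.

- **(M)** $\mathfrak g=\mathfrak h=X=M_n(F)$.
- **(D)** $\mathfrak g=\mathfrak h=X=\mathbb D$, a central division algebra of degree $n$.
- **(S)** $\mathfrak g=\operatorname{End}V$, $\mathfrak h$ is the centralizer of $\zeta$, and $X$ is the conjugacy class of $\tau$. Here $\tau,\zeta$ are fixed and preserve $\Lambda_\circ$.

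In (M) and (D), $P_y$ is the reduced characteristic polynomial of $y$. In (S), it is the polynomial of the pair $(y,\zeta)$, and $\phi_\Lambda$ denotes the indicator function of $\{y:y\Lambda\subset\Lambda\}$.

Give a maximal order of $\mathfrak h$ additive volume $1$, and let $c_H$ be the additive volume of its unit group. Normalize $d^\times h$ so that this unit group has volume $1$. For regular $P=P_{y_0}$ put
$$\operatorname{Orb}(P,\phi)=\int_{H/L^\times}\phi(hy_0h^{-1})\,d^\times h,$$
and put $\operatorname{Orb}(P,\phi)=0$ if there is no such $y_0$.

Fix a regular $y_0$, with polynomial $P$. For $y\in X$ define
$$T_y:\mathfrak h\to\mathfrak a_y,\qquad T_yh=yh-hy_0 .$$
Here $\mathfrak a_y=\mathfrak g$ in (M) and (D), and $\mathfrak a_y=\{u:yu=u\bar y_0\}$ in (S). The map $T_y$ is right $L$-linear, and $\ker T_{y_0}=L$.

In (S), give $\mathfrak a_y\cap\operatorname{Hom}(\Lambda,\Lambda')$ the volume $q^{n[\Lambda':\Lambda]}$ whenever $y_0\Lambda\subset\Lambda$ and $y\Lambda'\subset\Lambda'$. In all three models $\mathfrak a_{y_0}$ is the tangent space of $X$ at $y_0$, and its measure defines an invariant measure $dy$ on $X$.

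**Lemma 3.1.** $|\det T_y|=|\operatorname{Res}(P,P_y)|$.

*Proof.* In (M) and (D), compare eigenvalues. In (S) we follow [LM, Lemmas 4.9, 4.10].

Let $V,V'$ carry pairs $(\tau,\zeta)$ and $(\tau',\zeta')$, one of them regular. In $W=\operatorname{Hom}(V,V')$ let $W_\tau^\pm$ and $W_\zeta^\pm$ be the linear and antilinear maps. Normalize their measures as above, and that of $W$ with the exponent $2n$ in place of $n$.

The maps $Tu=\tau'u-u\tau$ and $Su=\zeta'u-u\bar\zeta$ induce isomorphisms $W/W_\tau^+\cong W_\tau^-$ and $W/W_\zeta^-\cong W_\zeta^+$. They do so also for maps between stable lattices, so they preserve measures. Thus $T|_{W_\zeta^+}$ and $S|_{W_\tau^-}$ have the same moduli as the sum maps $W_\tau^+\oplus W_\zeta^+\to W$ and $W_\tau^-\oplus W_\zeta^-\to W$. Composition with the element $z$ of the regular pair shows that these two moduli agree. Finally $STh=x'h-hx$ on $W_\zeta^+$, and this map has determinant $\operatorname{Res}^2$. ∎

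Put $b=1$ in (M) and (D). In (S) let $b=(y_0-\bar y_0)^{-1}z$, the $y_0$-antilinear part of $\zeta$. Let $x\in L$ be the root of $P$, and put $\varepsilon(y)=P_y(x)\in L$. Then $\operatorname{Nm}\varepsilon(y)=\pm\operatorname{Res}(P,P_y)$.

**Lemma 3.2.** For $\dot y\in\mathfrak a_{y_0}$ we have $d\varepsilon(\dot y)=-P'(x)\dot x$, where $\dot x\in L$ is defined by
$$\operatorname{tr}_{L/F}(\ell\dot x)=\operatorname{Trd}(\ell b\dot y)\qquad(\ell\in L).$$
In particular, $d\varepsilon$ is right $L$-linear and surjective.

*Proof.* The claim is that $\dot x$ is the first-order variation of the root. In (M) and (D) this is the usual formula for simple eigenvalues.

In (S), put $\delta=y_0-\bar y_0$, so that $x=\bar y_0(\zeta+\bar\zeta)+\delta(\zeta-b)$. Write $\dot y=[u,y_0]=-\delta u$ with $u$ antilinear. Up to conjugation, this variation fixes $y_0$ and moves $\zeta$ by $[\zeta,u]$. It therefore moves the operator $x$ by $\delta[b,u]$. The usual formula now gives
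$$\operatorname{tr}_{L/F}(\ell\dot x)=\operatorname{tr}_E(\ell\delta[b,u])=\operatorname{tr}_F(\ell\delta bu)=\operatorname{tr}_F(\ell b\dot y).\qquad∎$$

So $y\mapsto P_y$ is a submersion on the regular set, and $\operatorname{Orb}(\cdot,\phi)$ is locally constant there for $\phi\in C_c^\infty(X)$.

Define a measure $\mu$ on the regular part of $\mathcal A$ as follows. Near $P$, it is the pullback under the affine bijection $P_1\mapsto P_1(x)$ of the additive Haar measure on $L$ with $\operatorname{vol}O_L^\times=1$. This is consistent because, by Hensel's lemma, the algebra $L$ and the volume of $\sum_{i<n}Ox^i$ are locally constant in $P$.

**Lemma 3.3.** $c_H^{-1}\int_X\phi\,dy=\int_{\mathcal A}\operatorname{Orb}(P,\phi)\,d\mu(P)$.

*Proof.* The non-regular set has measure zero. It suffices to show that $T_{y_0}:\mathfrak h/L\to\ker d\varepsilon$ has modulus $1$, when the same measure is used on $L\subset\mathfrak h$ and on the target of $d\varepsilon$.

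Take a curve $y(t)$ through $y_0$ with $d\varepsilon(\dot y)=1$. For $\ell\in L$ we have $T_{y(t)}\ell=t\dot y\ell+O(t^2)$ and $d\varepsilon(\dot y\ell)=\ell$. So for small $t$, $|\det T_{y(t)}|$ is $|t|^n$ times the modulus in question. By Lemma 3.1 it equals $|\operatorname{Nm}\varepsilon(y(t))|=|t|^n$. ∎

Let $O^{\rm un}(P,f)$ be the orbital integral for $(E,E')$ at $s=0$ with the sign omitted. For $(E_1,E_2)$ this is $O_\beta$. In model (S) it equals $\operatorname{Orb}(P,(f\phi)_{\Lambda_\circ})$. Let $P_g$ be the polynomial of $(\tau,g\zeta g^{-1})$. The support of $\phi_{\Lambda_\circ}$ is $K/GL_n(O_E)$. So Lemma 3.3 gives, for measurable $\Psi\geq 0$ and $f\ge0$,
$$\int O^{\rm un}(P,f)\Psi(P)\,d\mu=c\int_Gf(g)\Psi(P_g)\,dg,\qquad c=\frac{\#GL_{2n}(O/\pi)}{\#GL_n(O_E/\pi)\,\#GL_n(O_{E'}/\pi)}.\tag{3.1}$$
In particular, our orbital integrals are integrable and have bounded support.

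We also use a standard estimate. For polynomials $p$ on $O^N$ of bounded degree whose largest coefficient has absolute value $1$,
$$\operatorname{vol}\{|p|\le t\}\le Ct^{\epsilon}\tag{3.2}$$
with uniform constants $C,\epsilon>0$. It follows by factoring in one variable and inducting on $N$.

## 4. A growth estimate

Put $\sigma(g)=1+\log_q\max(\|g\|,\|g^{-1}\|)$. For $f\in\mathcal H$, let $|f|$ be the pointwise absolute value on $G$, and let $\|f\|$ be the maximum modulus of the Satake transform on the torus $|\lambda_i|=1$.

**Lemma 4.1.** For bounded $B\subset\mathcal A$ there are $C,N$ such that, for all $f\in\mathcal H$ supported in $\sigma\le m$,
$$\int_BO^{\rm un}(P,|f|)\,d\mu\le Cm^N\|f\|.$$

*Proof.* Let $\Xi$ be Harish-Chandra's function on $G$. We use the following facts [Ma; Wa, §II.1]:

- $\int_K\Xi(gkg')\,dk=\Xi(g)\Xi(g')$;
- $\|f\|_{L^2(G)}\le\|f\|$;
- if $g$ has elementary divisors $\pi^{m_i}$ and $\rho=\sum_{i<j}|m_i-m_j|$, then $\operatorname{vol}(KgK)\asymp q^\rho$ and $\Xi(g)\ll\sigma(g)^{O(1)}q^{-\rho/2}$.

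They imply $\int|f|\Xi\ll m^{O(1)}\|f\|$, by Cauchy–Schwarz.

Let $H_\tau,H_\zeta\subset G$ be the centralizers of $\tau,\zeta$. The integral of $\Xi$ over the part $\sigma\le m$ of either group is $\ll m^{O(1)}$. For a quadratic field this follows directly from the Cartan decomposition. For $F\times F$ one also uses
$$\sum_{i,j}|m_i-m'_j|-\sum_{i<j}\big(|m_i-m_j|+|m'_i-m'_j|\big)=\int_{\mathbb R}\big(\#\{i:m_i\le t\}-\#\{j:m'_j\le t\}\big)^2dt\ge0 .$$

Suppose $P_g\in B$, and put $\zeta_g=g\zeta g^{-1}$. Choose $r=r(B)\ge0$ such that $\pi^rx$ is integral. The $O[\pi^rx]$-span $R$ of $1,\tau,\pi^r\zeta_g,\pi^r\tau\zeta_g$ is a ring. The lattice $\Lambda=R\Lambda_\circ$ is $\tau$-stable and lies at distance $O(\sigma(g))$ from $\Lambda_\circ$. The lattice $\Lambda+\zeta_g\Lambda\subset\pi^{-r}\Lambda$ is $\zeta_g$-stable. Hence $g\in h\Omega h'$, where $\Omega$ is a fixed compact bi-$K$-invariant set, $h\in H_\tau$, $h'\in H_\zeta$, and $\sigma(h),\sigma(h')\ll\sigma(g)$.

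Since $1_\Omega\ll\Xi$ and $|f|$ is bi-$K$-invariant,
$$\int_{P_g\in B}|f|\ll\iint_{\sigma(h),\sigma(h')\ll m}\int_G|f(g)|\,\Xi(h^{-1}gh'^{-1})\,dg\,dh\,dh'\ll m^{O(1)}\int|f|\Xi .$$
Now apply (3.1). ∎

Let $\mathcal C$ be the Fréchet algebra of smooth symmetric functions on the torus $|\lambda_i|=1$. It contains $\mathcal H$ as a dense subalgebra, and it contains $w$. A Laurent polynomial with exponents in $[-m,m]$ corresponds to a function supported in $\sigma\le m+1$. So by Fourier expansion and Lemma 4.1, $O_\alpha$ and $O_\beta$ extend to continuous linear maps
$$\mathcal C\to L^1_{\rm loc}(\mathcal A,\mu).$$

Call a regular $P$ *good* if
$$\sum_mq^{-m(n-1/4)}O^{\rm un}(P,f\mathsf T_m)<\infty$$
for both choices of $(E,E')$ and all $f\ge0$ in $\mathcal H$. We have $\|\mathsf T_m\|\ll m^{O(1)}q^{m(n-1/2)}$, and there are only countably many double cosets. So almost every $P$ is good. At good $P$, the values $O_\alpha(P,wf)$ and $O_\beta(P,wf)$ are defined by absolutely convergent series.

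## 5. An intertwining operator

From now on (S) refers to $(E_1,E_2)$. Put $e=2$ in (S), and $e=1$ otherwise. For $u\in\mathfrak g$ put $|u|=|\operatorname{Nrd}u|=q^{-e\nu(u)}$. Then $\nu(\ell)=v(\operatorname{Nm}\ell)$ for $\ell\in L$, and $d^\times h=c_H^{-1}|h|^{-n}dh$. In (S), the relation $z^2=\chi(x)$ gives $\nu(b)=\omega/2$.

The reduced trace identifies the dual $\mathfrak a_y^*$ with $\mathfrak g$ in (M) and (D), and with $\{\xi:\xi y=\bar y_0\xi\}$ in (S). We use an additive character of conductor $O$ and dual measures. The functional equation of Godement–Jacquet [GJ] for the trivial representation is the meromorphic identity
$$\int_{\mathfrak a_y}\Theta(u)|u|^{s-n}du=\Gamma(s)\int_{\mathfrak a_y^*}\hat\Theta(\xi)|\xi|^{-s}d\xi\qquad(\Theta\in C_c^\infty).\tag{5.1}$$
The right integral converges for $\operatorname{Re}s<1$. In (S), $\mathfrak a_y$ is a left translate of $M_n(E_1)$, and translation preserves (5.1).

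In (M) and (S) put $Z(s)=\prod_{i=1}^n(1-q^{-e(i+s)})^{-1}$. The mean of $|u|^s$ on $M_n(O)$, respectively $M_n(O_{E_1})$, is $Z(s)/Z(0)$. So $\Gamma(s)=Z(s-n)/Z(-s)$.

Define, by meromorphic continuation from large $\operatorname{Re}s$,
$$\mathcal M_s\phi(y')=\Gamma(s)^{-1}\int_X\phi(y)|y-y'|^{s-n}dy,\qquad \mathcal D=\frac1{e\log q}\frac{d}{ds}\mathcal M_s\Big|_{s=0}.$$
In (M) and (D) these are the Fourier multipliers $|\xi|^{-s}$ and $\nu(\xi)$.

In (M) and (S), let $\Lambda_y$ be the largest sublattice of $\Lambda$ with $\phi_{\Lambda_y}(y)=1$, and put $N_\Lambda(y)=q^{[\Lambda:\Lambda_y]}$. In (M), let $\mathsf k$ act on families by multiplication by $k(\Lambda)$.

**Lemma 5.1.** Each $\mathcal M_s\phi_\Lambda$ is a finite linear combination of functions $N_{\Lambda'}^{s-n}$, with meromorphic coefficients that are regular for $\operatorname{Re}s<1$. The family $\phi=(\phi_\Lambda)$ satisfies $\mathcal M_0\phi=\phi$ and
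$$\mathcal D\phi=(w-n)\phi\ \text{ in (S)},\qquad \mathcal D\phi=(w-n-\mathsf k)\phi\ \text{ in (M)}.$$

*Proof. Model (S).* Summing over the $O_{E_1}$-sublattices of $\Lambda_y$ gives $\mathsf L_s\phi=Z(s)N^{-n-s}$.

Choose $y_1\in X$ preserving $\Lambda$. Parametrize a sublattice together with a point $y$ preserving it as $(g\Lambda,gy_1g^{-1})$. With the additive measure of mass one on $\operatorname{End}\Lambda$, this gives
$$\Gamma(s)\,\mathcal M_s(\mathsf L_s\phi)_\Lambda(y')=Z(0)\int_{\operatorname{End}\Lambda}|gy_1-y'g|^{s-n}dg .$$
The linear map $g\mapsto gy_1-y'g$ sends $\operatorname{End}\Lambda$ onto the antilinear maps $\Lambda\to\Lambda+y'\Lambda$, as one sees on an $O_{E_1}$-basis. Moreover $(\Lambda+y'\Lambda)/\Lambda\cong\Lambda/\Lambda_{y'}$. So the right side equals $Z(s-n)N_\Lambda(y')^{s-n}$.

Thus $\mathcal M_s\mathsf L_s\phi=Z(-s)N^{s-n}$. Applying the finite operator $\mathsf P_s$ gives $\mathcal M_s\phi=Z(-s)\mathsf P_sN^{s-n}$. Near $s=0$ this equals $\mathsf P_s\mathsf L_{-s}\phi$, and we differentiate.

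*Model (M).* Summing over sublattices of the two summands of $\Lambda_y$ gives
$$\mathsf L_{s/2}\,q^{s\mathsf k/2}\phi=Z(0)Z(s)\,q^{s\mathsf k/2}N^{-n-s}.$$
For $\Lambda=O^n\oplus\zeta O^n$ we have
$$Z(s)N_\Lambda(y)^{-n-s}=Z(0)\int_{M_n(O)}1_{M_n(O)}(yg)|g|^sdg .$$
Substituting $g'=yg$, the convolution of this function with $|\cdot|^{s-n}$ is
$$Z(0)\iint_{M_n(O)^2}|g'-y'g|^{s-n}dg\,dg'=Z(s-n)N_\Lambda(y')^{s-n}.$$
For general $\Lambda$, an affine change of variable gives $\mathcal M_s(Z(s)N^{-n-s})=q^{-s\mathsf k}Z(-s)N^{s-n}$. Hence
$$\mathcal M_s\phi=Z(0)Z(-s)\,q^{-s\mathsf k/2}\,\mathsf P_{s/2}\,q^{-s\mathsf k/2}N^{s-n}.$$
Near $s=0$ this equals $q^{-s\mathsf k/2}\mathsf P_{s/2}\mathsf L_{-s/2}\,q^{-s\mathsf k/2}\phi$, and we differentiate. ∎

## 6. The resultant transform

Let $P$ be irreducible and regular. Let $\varpi$, $d_P$ and $\mathfrak d$ be a uniformizer, the residue degree and the different of $L/F$, and put $q_L=q^{d_P}$. Let $c_P$ be the mean of $v(\operatorname{Nm}\ell)$ over $\ell\in P'(x)\mathfrak d^{-1}$.

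Suppose that $\Phi\in L^1(\mu)$ has bounded support and is constant near $P$. For $\operatorname{Re}s>0$ put
$$I_\Phi(s)=(1-q_L^{-s})\int|\operatorname{Res}(P,P_1)|^{s-1}\Phi(P_1)\,d\mu(P_1).$$
The resultant vanishes only at $P_1=P$. By the definition of $\mu$, the function $I_\Phi$ is entire and $I_\Phi(0)=\Phi(P)$. Define
$$\mathcal R\Phi(P)=\frac{I'_\Phi(0)}{\log q}+c_P\Phi(P).$$
If $\Phi$ vanishes near $P$, then
$$\mathcal R\Phi(P)=d_P\int|\operatorname{Res}(P,P_1)|^{-1}\Phi(P_1)\,d\mu(P_1).\tag{6.1}$$

**Proposition 6.1.** Let $P=P_{y_0}$ be irreducible and regular. In (M) and (S), let $\phi=\phi_\Lambda$ and assume that $P$ is good. In (D), let $\phi\in C_c^\infty(\mathbb D)$. Then
$$\operatorname{Orb}(P,\mathcal D\phi)=(\mathcal R+\nu(b))\operatorname{Orb}(\cdot,\phi)(P).$$

*Proof.* Choose a lattice $\mathfrak h_0\subset\mathfrak h$ stable under right multiplication by $O_L$, and put $\Psi=1_{\mathfrak h_0}-1_{\mathfrak h_0\varpi}$. Then $\int_{L^\times}\Psi(h\ell)\,d^\times\ell=1$ for $h\ne0$. We expand
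$$J(s)=\int_H\Psi(h)|h|^s\,\mathcal M_s\phi(hy_0h^{-1})\,d^\times h$$
in two ways as $s\to0^+$.

*Step 1: direct expansion.* In (M) and (S), the function $|h|N_{\Lambda'}(hy_0h^{-1})$ is bounded on $\mathfrak h_0\cap H$. Indeed, $h$ and $(hy_0h^{-1})h=hy_0$ are bounded there, so the sublattice whose index defines $N_{\Lambda'}$ contains the image under $h$ of a fixed lattice. Also $\operatorname{Orb}(P,N_{\Lambda'}^{1/4-n})<\infty$, since $N^{1/4-n}\le\mathsf L_{-1/4}\phi$ and $P$ is good.

By Lemma 5.1, $J$ is therefore meromorphic for $\operatorname{Re}s>0$, and dominated convergence gives
$$J(s)=\operatorname{Orb}(P,\phi)+es\log q\Big(\operatorname{Orb}(P,\mathcal D\phi)-\int\Psi(h)\nu(h)\phi(hy_0h^{-1})\,d^\times h\Big)+o(s).\tag{6.2}$$
In (D) the same conclusions hold because $\Psi$ has compact support in $H$.

*Step 2: Fourier transform.* For large $s$,
$$\Gamma(s)J(s)=c_H^{-1}\iint\phi(y)\Psi(h)|T_yh|^{s-n}\,dh\,dy .$$
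Off the orbit of $y_0$, the map $T_y$ is invertible by Lemma 3.1. At $y=h_1y_0h_1^{-1}$, Lemma 3.2 gives $\ker T_y^*=Lbh_1^{-1}$. So every nonzero element of $\ker T_y^*$ is invertible in $\mathfrak g$.

In (M) and (D), the map $(y,h)\mapsto T_yh$ is a submersion wherever $h\ne0$. Indeed, a covector $\xi$ killing its differential satisfies $T_y^*\xi=0$ and $h\xi=0$, and so is zero.

In (S), write $\phi\,dy$ as the image of a Haar measure on $GL(\Lambda)$ under $g\mapsto y=gy_1g^{-1}$, and use the map $(g,h)\mapsto g^{-1}T_yh\in\mathfrak a_{y_1}$. A covector killing its differential satisfies $T_y^*(\xi g^{-1})=0$ and $h(\bar y_0-y_0)\xi=0$. Again it is zero.

In every model, the pushforward of $c_H^{-1}\phi\Psi\,dh\,dy$ therefore has a density $\Theta\in C_c^\infty$. Apply (5.1) to $\Theta$. For small $s>0$ we get
$$J(s)=c_H^{-1}\iint\phi(y)\hat\Psi(T_y^*\xi)|\xi|^{-s}\,d\xi\,dy .$$
Let $\mathbb E$ denote the mean over $\eta$ in the dual lattice $\mathfrak h_0^*$. Substituting $\eta=T_y^*\xi$ and using Lemma 3.1, we obtain
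$$J(s)=(1-q_L^{-es})\,c_H^{-1}\int\phi(y)|\operatorname{Res}(P,P_y)|^{es-1}C(y,s)\,dy,\tag{6.3}$$
where $C(y,s)=\mathbb E\,|\varepsilon(y)(T_y^*)^{-1}\eta|^{-s}$. Step 3 shows that $C$ is bounded for small $s$, which justifies the interchange of integrals.

*Step 3: the function $C$.* Near a point of the orbit, trivialize $\mathfrak a_y$ analytically, preserving its measure and $L$-structure. Choose $L$-bases and put $D(y)=\det_LT_y$. By Lemma 3.1, we can scale the bases so that $D(y)/\varepsilon(y)\in O_L^\times$ off the orbit. Then
$$C(y,s)=\mathbb E|B_y\eta|^{-s},\qquad B_y=D(y)(T_y^*)^{-1}.$$
The map $B_y$ is an adjugate, so it extends continuously across the orbit. On the orbit $T_y$ has $L$-corank one, and $B_y$ has image $\ker T_y^*$. So the polynomial $\eta\mapsto\operatorname{Nrd}(B_y\eta)$ is never identically zero. By (3.2), locally uniformly in $y$,
$$C(y,s)=1+es\log q\cdot C_1(y)+O(s^2),$$
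where $C_1(y)=\mathbb E\,\nu(B_y\eta)$ is continuous. We claim that
$$C_1(hy_0h^{-1})=c_P+\nu(b)-\nu(h)\qquad\text{if }h\in H,\ \Psi(h)=1.\tag{6.4}$$

Since $T_{hyh^{-1}}(hu)=hT_yu$, replacing $\mathfrak h_0$ by $h^{-1}\mathfrak h_0$ reduces this to $h=1$. Then $\mathfrak h_0\cap L=O_L$. Write $\eta|_L=\operatorname{tr}_{L/F}(\ell_\eta\,\cdot)$, so that $\ell_\eta$ is uniformly distributed in $\mathfrak d^{-1}$. Write $B_{y_0}\eta=\ell'b$. For $\ell\in L$ we have
$$\operatorname{Trd}\big(B_y\eta\cdot(y-y_0)\ell\big)=\eta(\ell D(y)).$$
Differentiate at $y_0$ in a direction with $\dot x\ne0$. Lemma 3.2 gives $\ell'\dot x=\ell_\eta\dot D$ and $\dot D\in O_L^\times P'(x)\dot x$. So $\ell'$ is uniformly distributed in $P'(x)\mathfrak d^{-1}$, which proves (6.4).

*Step 4: comparison.* As $s\to0^+$, the positive measures
$$(1-q_L^{-es})\,c_H^{-1}|\operatorname{Res}(P,P_y)|^{es-1}dy$$
converge to $\operatorname{Orb}(P,\cdot)$ on $C_c^\infty(X)$, by Lemma 3.3 and the identity $I_\Phi(0)=\Phi(P)$. By positivity they converge on $C_c(X)$ as well. With $\Phi=\operatorname{Orb}(\cdot,\phi)$, formula (6.3) becomes
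$$J(s)=I_\Phi(es)+es\log q\cdot\operatorname{Orb}(P,\phi C_1)+o(s).$$
Insert (6.4) and compare with (6.2). The terms containing $\nu(h)$ cancel. ∎

**Corollary 6.2.** For $f\in\mathcal H$ and good irreducible $P$,
$$(\mathcal R+n+\tfrac\omega2)\,O_\alpha(\cdot,f)(P)=O_\alpha(P,wf)+\partial O(P,f).\tag{6.5}$$
If $\omega(P)$ is even, then also
$$(\mathcal R+n+\tfrac\omega2)\,O_\beta(\cdot,f)(P)=O_\beta(P,wf).\tag{6.6}$$

*Proof.* For (6.6), combine Lemma 5.1 and Proposition 6.1 in model (S).

For (6.5), apply them in model (M) to each term of (2.3) at $s=0$. All but finitely many terms vanish on a fixed neighbourhood of $P$. By (3.1), the terms have common bounded support and summable $L^1$-norms. So by (6.1), $\mathcal R$ may be applied termwise. The terms containing $\omega/2-k(\Lambda)$ add up to $\partial O(P,f)$. ∎

## 7. Proof of Theorem A

We prove by induction on $n$ that $\Phi_f=O_\alpha(\cdot,f)-O_\beta(\cdot,f)$ vanishes on all regular polynomials, for all $f\in\mathcal H$. By (2.1), the induction hypothesis and (2.4), $\Phi_f$ is supported on irreducible $P$ with $\omega(P)$ even. For $n=1$ this needs no hypothesis.

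### 7.1. Transfer to the division algebra

The regular polynomials that occur in $\mathbb D$ are exactly the irreducible ones, and $\operatorname{vol}(\mathbb D^\times/L^\times)=d_P$. Put $u_f(y)=\Phi_f(P_y)/d_{P_y}$, so that $\operatorname{Orb}(\cdot,u_f)=\Phi_f$. By §4 and Lemma 3.3, $f\mapsto u_f$ extends to a continuous map $\mathcal C\to L^1_{\rm loc}(\mathbb D)$.

Write $\Delta(y)=\Delta(P_y)$ and $\omega(y)=\omega(P_y)=\nu(\chi(y))$. Every $u_f$ is supported on
$$\mathbb D^+=\{y:\omega(y)\text{ is finite and even}\}.$$
For $f\in\mathcal H$, the function $u_f$ has bounded support and is locally constant where $\Delta\ne0$. By (3.1) and (3.2), $u_f\cdot(1+|v(\Delta)|)$ is integrable.

Let $\mathfrak P$ be the maximal ideal of $O_{\mathbb D}$. Its residue field has $Q=q^n$ elements. Let $\mathsf A_i$ be averaging over cosets of $\mathfrak P^i$. The dual lattice of $\mathfrak P^i$ is $\mathfrak P^{1-n-i}$. Comparing Fourier multipliers, we find that $\mathcal W=\mathcal D+n+\omega/2$ is given by
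$$\mathcal Wu(y)=\big(\tfrac12\omega(y)-r\big)u(y)+\sum_{i\le r}\mathsf A_iu(y)\qquad\text{if $u$ is constant on }y+\mathfrak P^r.\tag{7.1}$$
We use this formula for every integrable $u$ that is constant near $y$.

Let $f\in\mathcal H$. Apply Proposition 6.1 in model (D) to $u_f1_{v(\Delta)\le N}$, and let $N\to\infty$. Together with Corollary 6.2 and (2.4), this gives
$$\mathcal Wu_f=u_{wf}\quad\text{almost everywhere on }\mathbb D^+.\tag{7.2}$$
We also need the weak form
$$\int u_{wf}\,\psi=\int u_f\,\mathcal W\psi\qquad(\psi\in1_{\mathbb D^+}C_c^\infty(\mathbb D)).\tag{7.3}$$
For $\psi_N=\psi1_{v(\Delta)\le N}$ in place of $\psi$, it follows from (7.2), because the $\mathsf A_i$ are symmetric. Since $\Delta$ and $\operatorname{Nrd}\chi$ are polynomials, on a bounded set all the $\psi_N$ are constant on $y+\mathfrak P^r$ for some $r\ll1+|v(\Delta(y))|$. So $|\mathcal W\psi_N|\ll1+|v(\Delta)|$ there, uniformly in $N$. Dominated convergence proves (7.3).

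### 7.2. The operator on $\mathbb D^+$

Put $r_0=0$ if $\chi=T(T-1)$, and $r_0=\lfloor n/2\rfloor$ if $\chi$ is Eisenstein. If $\nu(y)<r_0$, then $\omega(y)=2\nu(y)$. So $\mathbb D^+$ is the disjoint union of the nonempty open sets
$$S_0=\mathbb D^+\cap\mathfrak P^{r_0},\qquad S_k=\{y:\nu(y)=r_0-k\}\quad(k\ge1).$$

**Lemma 7.1.** Let $y\in S_k$, and let $u$ be integrable and constant near $y$. Then
$$\mathcal Wu(y)=\sum_{i\le r_0-k}\mathsf A_iu(y)+\sum_{i>r_0-k}\mathsf A_i\big(u-u(y)1_{\mathbb D^+}\big)(y).$$

*Proof.* By (7.1), we must show that for large $r$
$$\sum_{r_0-k<i\le r}\mathsf A_i1_{\mathbb D^+}(y)=r-\tfrac12\omega(y).\tag{7.4}$$
For $k\ge1$ every term is $1$, and this is clear.

For $k=0$, put $Y_d=\{y\in\mathfrak P^{r_0}:\omega(y)\ge2r_0+d\}$, so that $Y_0=\mathfrak P^{r_0}$. We claim that $Y_d$ is a union of cosets of $\mathfrak P^{r_0+d}$. We claim also that for $d\ge1$ the proportion of $Y_{d+1}$ in each of these cosets is a constant less than $1$, independent of $d$.

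- If $\chi=T(T-1)$, then $Y_d=\mathfrak P^d\cup(1+\mathfrak P^d)$.
- If $\chi$ is Eisenstein and $n$ is odd, then $Y_1=\mathfrak P^{r_0+1}$ and $Y_2=\emptyset$.
- Let $\chi$ be Eisenstein and $n$ even. For $y\in Y_d$ and $t\in\mathfrak P^{r_0+d}$ with $d\ge1$, we have $\nu(y)=n/2$ and
$$\chi(y+t)\equiv\chi(y)+(1+\iota)(ty)\pmod{\mathfrak P^{n+d+1}},$$
where $\iota$ is conjugation by $y$. On $\mathfrak P^{n+d}/\mathfrak P^{n+d+1}$, the map $\iota$ is a semilinear involution for $\mathbb F_{q^n}/\mathbb F_{q^{n/2}}$, and it fixes $\chi(y)$. The map $1+\iota$ surjects onto the fixed vectors. So the proportion is $q^{-n/2}$.

This proves the claims. Thus $\omega-2r_0-d$ has the same distribution on all these cosets, for all $d\ge1$. The proportions $p_d$ of $\mathbb D^+$ in them therefore satisfy $p_d+p_{d+1}=1$.

If $\omega(y)=2r_0+2j$, the first $2j$ terms of (7.4) add up to $j$, and the remaining terms equal $1$. The total is $r-r_0-j$, as required. ∎

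**Lemma 7.2.** For every $f\in\mathcal C$, the function $u_f$ is almost everywhere constant on each $S_k$.

*Proof.* Let $B\subset\mathfrak P^{r_0-k}$ be a coset of $\mathfrak P^r$. Let $\psi$ be supported on $B\cap S_k$, have integral zero, and be constant on the intersection of $S_k$ with each coset of $\mathfrak P^{r+1}$. By Lemma 7.1, on $\mathbb D^+$ we have
$$\mathcal W\psi=-c_B\psi,\qquad c_B=\sum_{r_0-k<i\le r}\mathsf A_i1_{\mathbb D^+}|_B\ \ge0 .$$
By (7.3) and continuity, $\int u_{(w+c_B)f}\,\psi=0$ for all $f\in\mathcal C$. By (2.2), $w+c_B$ is invertible in $\mathcal C$. So every $u_f$ is orthogonal to all these $\psi$.

It follows that $u_f$ has the same mean on every nonempty set $B\cap S_k$. This proves the lemma. ∎

### 7.3. The radial part

Let $U_k(f)$ be the value of $u_f$ on $S_k$, and let $m_k(f)$ be the mean of $u_f$ on $\mathfrak P^{r_0-k}$. These are continuous linear forms on $\mathcal C$. Let $p_0>0$ be the proportion of $S_0$ in $\mathfrak P^{r_0}$, and put $\kappa=1-Q^{-1}$. Then
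$$m_0=p_0U_0,\qquad m_k=Q^{-1}m_{k-1}+\kappa U_k\quad(k\ge1).\tag{7.5}$$
For $f\in\mathcal H$, formula (7.2) and Lemma 7.1 give $U_k(wf)=\sum_{i\ge k}m_i(f)$. Taking differences and using continuity, we get
$$U_k(f)-U_{k+1}(f)=m_k(w^{-1}f)\qquad(f\in\mathcal C).\tag{7.6}$$

**The case $n=1$.** Here $P=T-x$ with $x\in F$. By (2.3), $O_\alpha(P,1_K)$ equals $\sum_{k=0}^\omega(-1)^k$ if $x\in O$, and is zero otherwise.

On the other side, the $O_{E_1}$-lattices form a single $F^\times$-orbit. They are $\zeta$-stable exactly when $x\in O$, because $z^2=\chi(x)$ and $(\tau-\bar\tau)\zeta=x+z-\bar\tau(\zeta+\bar\zeta)$. So $u_{1_K}=0$.

By (7.5) and (7.6), $u_f=0$ implies $u_{w^{-1}f}=0$. Also $f\mapsto u_f$ kills the ideal $(\lambda_1\lambda_2-1)\mathcal C$, since scaling one lattice by $\pi$ does not change the orbital integrals. Modulo this ideal,
$$w^{-1}\equiv\frac{1+a^2-a(\lambda_1+\lambda_2)}{1-a^2},$$
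and this element generates $\mathcal H/(\lambda_1\lambda_2-1)$. Hence $u_f=0$ for all $f\in\mathcal H$.

**The case $n\ge2$.** Fix $f\in\mathcal H$. Since $u_f$ has bounded support, $U(t)=\sum_kU_k(f)t^k$ is a polynomial. Put $\theta=p_0/\kappa-1$, so that $1+\theta\neq0$. In terms of generating series, (7.5) and (7.6) read
$$(1-t/Q)\sum m_kt^k=\kappa\Big(\sum U_kt^k+\theta U_0\Big),\qquad U_0-(1-t)\sum U_kt^k=t\sum m_k(w^{-1}\,\cdot\,)t^k .$$
Solving these gives, for small $t$,
$$\rho(t):=\frac{(1-t)\big(U(t)+\theta U_0(f)\big)}{1+\theta(1-t)}=U_0\Big(\frac{wf}{w-\gamma(t)}\Big),\qquad \gamma(t)=\frac{-\kappa t}{(1-t)(1-t/Q)}.\tag{7.7}$$
We have $\gamma(Q/t)=\gamma(t)$. For real $t\le0$,
$$0\le\gamma(t)\le\gamma(-\sqrt Q)=\frac{1-a^n}{1+a^n}<n\,\frac{1-a}{1+a}.$$
The last inequality is $\tanh(n\vartheta)<n\tanh\vartheta$, where $a=\exp(-2\vartheta)$.

By (2.2), the right side of (7.7) is therefore analytic along the whole half-line $t\le0$. Hence the rational function $\rho$ satisfies $\rho(t)=\rho(Q/t)$. It is regular at $0$, and therefore also at $\infty$. So it has at most one pole, counted with multiplicity.

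A nonconstant rational function with this property is injective, which contradicts the symmetry. Thus $\rho$ is constant, and $\rho(1)=0$ gives $\rho=0$. Then $U_0(f)=\rho(0)=0$, and so $U(t)=0$.

In both cases $u_f=0$ almost everywhere. Since $\Phi_f$ is locally constant on the regular set, it vanishes there. This proves Theorem A. ∎

## 8. Proof of Theorem B

Let $c$ and $P_g$ be as in (3.1), for $(E_1,E_2)$. Let $P$ be irreducible and regular with $\omega(P)$ odd. Then $\operatorname{Res}(P,P_g)\neq0$ for all $g$, and we put
$$\mathcal I(P,f)=c\int_Gf(g)\,|\operatorname{Res}(P,P_g)|^{-1}dg .$$

**Proposition 8.1.** $\partial O(P,f)=d_P\,\mathcal I(P,f)$.

*Proof.* Both sides are locally constant in $P$, so we may assume that $P$ is good. By (2.4), $O_\alpha(\cdot,f)$ vanishes near $P$, and $O_\alpha(P,wf)=0$. So (6.5) and Theorem A give
$$\partial O(P,f)=\mathcal RO_\alpha(\cdot,f)(P)=\mathcal RO_\beta(\cdot,f)(P).$$
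Now apply (6.1) and (3.1). ∎

Let $\mathbb X$ be connected, and let $\beta$ have polynomial $P$. The Rapoport–Zink space has one closed point of each height. Take two of them, $\mathbb X_1$ and $\mathbb X_2$, related through their framings by an isogeny $\varphi:\mathbb X_2\to\mathbb X_1$ of height $m\geq0$. Let $Z_i$ be the deformation space of $\mathbb X_i$ with its $O_{E_i}$-action given by $\beta_i$. We work over $O_{\breve F}$; the extension of scalars in [LM] does not change the intersection schemes.

The next formula is of the type proved by Li and Howard–Li [Li1, HL]. For $f=1_K$ it is [HL, Thm. A]. We include a proof by their method, to fix the normalization for general $f$.

**Proposition 8.2.** Let $f$ be the indicator function of a double coset of integral matrices with $v(\det)=m$. The intersection number of $Z_1$ with the Hecke translate of $Z_2$ by $f$ is $\mathcal I(P,f)$.

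*Proof.* Let $M_N$ be the deformation space of $\mathbb X_1$ with a Drinfeld level structure on $\pi^{-N}\Lambda_\circ/\Lambda_\circ$. Let $Z_{i,N}\to Z_i$ classify $O_{E_i}$-linear level structures. By [Dr, §4], these spaces are regular and local. They are finite flat and generically Galois over level $0$, of degrees
$$\delta_N=\#GL_{2n}(O/\pi^N),\qquad \delta_{i,N}=\#GL_n(O_{E_i}/\pi^N).$$
For $N\ge1$, the values of the level structure on a basis form a regular system of parameters.

For $g\in\operatorname{supp}f$ there is a finite map $j_g:Z_{2,N+m}\to M_N$. It sends $(Y,\psi)$ to $Y/\psi(g^{-1}\Lambda_\circ/\Lambda_\circ)$, with the level structure induced by $\psi g^{-1}$.

Checking at generic points, the Hecke translate of $Z_2$ is the image in $M_0$ of
$$\delta_{2,N+m}^{-1}\sum_{g\in K\backslash\operatorname{supp}f}j_{g*}[Z_{2,N+m}].$$
In the same way, the pullback of $Z_1$ to $M_N$ is $\delta_{1,N}^{-1}\sum_kk[Z_{1,N}]$, where $k$ runs over $GL_{2n}(O/\pi^N)$. By the projection formula, the intersection number is
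$$\frac{\delta_N}{\delta_{1,N}\delta_{2,N+m}}\int f(g)\operatorname{len}(j_g^{-1}Z_{1,N})\,dg=c\,q^{-2n^2m}\int f(g)\operatorname{len}(j_g^{-1}Z_{1,N})\,dg .$$
There are no higher Tor terms, because the spaces are regular and the intersections have finite length, as we now show.

Fix $r$. For $N\ge1$, the maximal ideal at level $N$ lies in the square of the maximal ideal at level $N+1$. So for large $N$ the universal deformations are constant modulo the $r$-th power of the maximal ideal. To this order, the level structures identify $M_N$ with $\operatorname{Hom}_O(\pi^{-N}\Lambda_\circ,\mathbb X_1)$, and $Z_{i,N}$ with $\operatorname{Hom}_{O_{E_i}}(\pi^{-N}\Lambda_\circ,\mathbb X_i)$. By rigidity, $j_g$ becomes $\psi\mapsto\psi'=\varphi\psi g^{-1}$.

To order $r$, the scheme $j_g^{-1}Z_{1,N}$ is therefore the kernel of
$$\operatorname{Hom}_{O_{E_2}}(\pi^{-N-m}\Lambda_\circ,\mathbb X_2)\longrightarrow\operatorname{Hom}_{O_{E_1}\text{-anti}}(\pi^{-N}\Lambda_\circ,\mathbb X_1),\qquad\psi\mapsto\tau\psi'-\psi'\tau .$$
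The proof of Lemma 3.1 applies verbatim to the Dieudonné modules over $\breve F$; compare [LM, Prop. 4.8]. Since $\operatorname{ht}\varphi=v(\det g)$, it shows that this map is an isogeny of degree $q^{2n^2m}|\operatorname{Res}(P,P_g)|^{-1}$.

This degree is bounded independently of $N$ and of $g\in\operatorname{supp}f$. Take $r$ larger than the bound. By Nakayama's lemma, the degree is then the length of $j_g^{-1}Z_{1,N}$. ∎

*Proof of Theorem B.* First let $\mathbb X$ be connected. By linearity and invariance under $\pi^{\mathbb Z}$, we may take $f$ as in Proposition 8.2.

The cycle $Z(\beta_1)$ has one component in each height of a fixed parity, hence $n$ components modulo $\pi^{\mathbb Z}$. If $E_2$ is ramified, $Z(\beta_2)$ has one component in every height. If $E_2$ is unramified, the locus $Z_2$ in a given height belongs to exactly one of $Z(\beta_2)$ and $Z(\bar\beta_2)$, according to the action on the Lie algebra, and this alternates with the height.

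We have $\operatorname{vol}(L^\times/\pi^{\mathbb Z})=n/d_P$. So the geometric side of the main identity in either part of Theorem B equals
$$\frac{d_P}{n}\cdot n\,\mathcal I(P,f)=\partial O(P,f),$$
by Propositions 8.2 and 8.1. By Lemma 2.1 and (3.1), $\mathcal I(P,f)=\mathcal I(P,f^\vee)$. So the result also holds when $E_1$ is the ramified field.

For general $\mathbb X$, let $(\beta^0,\beta^1)$ be the connected–étale decomposition of $\beta$. Differentiate the first line of (2.1). Since $O(\alpha^0,\cdot,0)=0$, Theorem A gives
$$\partial O(\alpha,f)=r\sum_j\partial O(\alpha^0,f_j^0)\,O(\beta^1,f_j^1).$$
Insert the connected case and compare with the last line of (2.1). Neither $r$ nor $O(\beta^1,\cdot)$ changes when $\beta$ is replaced by $\beta^c$. This proves the main identities in (1) and (2).

Finally let $E_1=E_2$. The heights of the points of $Z(\beta_1)$ have constant parity, and $Z(\beta_2)=\gamma Z(\beta_1)$. The heights on $Z(\bar\beta_2)$ have the parity opposite to those on $Z(\beta_2)$, because conjugation changes the parity on the connected factor and leaves the étale factor unchanged. Under the parity condition, therefore, $\operatorname{Int}(\beta^c,f)=0$. ∎
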